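\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem*{theorem}{Theorem}
\newtheorem*{remark}{Remark}

\begin{document}

\title[]{\sc The exponent in Bohr's problem on sums of sines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sum of $n$ sines with distinct positive frequencies
has uniform norm at least $n^{2/3-o(1)}$. By an example of Bourgain,
the exponent is sharp.
\end{abstract}
\maketitle

\section{The result}

Let $A$ be a set of $n$ positive integers. Put
$$
K(A):=\max_{t\in\R}\Bigl|\sum_{a\in A}\sin at\Bigr|,
\qquad
M(n):=\inf_{|A|=n}K(A)\,.
$$
The problem of finding the rate of growth of $M(n)$ goes back to H.~Bohr
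(see \cite{Bou83}, \cite{Kah85}).

Parseval's identity gives $M(n)\ge\sqrt{n/2}$. If the sines could be
taken with arbitrary signs, the Rudin--Shapiro polynomials would attain
this order. With all signs positive, even the relation $M(n)=o(n)$ is not
obvious.

Bourgain \cite{Bou83} proved by a random construction that
$$
M(n)\le Cn^{2/3}.
$$

In the other direction, Konyagin \cite{Kon97} showed that the order
$\sqrt n$ is not attained:
$$
M(n)\ge c\,\sqrt{\frac{n\log n}{\log\log n}}
$$
(the letters $c,C$ stand for positive absolute constants, not always the
same). To our knowledge these are the best estimates available; see
\cite{Bra26} for a recent account. They leave room for any exponent
between $1/2$ and $2/3$.

We show that Bourgain's exponent is the true one.

\begin{theorem}
For every set $A$ of $n\ge3$ positive integers,
$$
K(A)\ge n^{2/3}\exp\bigl(-C\sqrt{\log n}\,\log\log n\bigr)\,.
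$$
Consequently, $M(n)=n^{2/3+o(1)}$ as $n\to\infty$.
\end{theorem}

The central step has a formal parallel in a note of Nazarov and Olevskii \cite{NO17}.
They start with a function $0\le F\le1$ and repeatedly replace it by
$F+F(1-F)h$, where $h$ is a cosine oscillating at a new, finer scale.
Each step decreases $\int F(1-F)$, and this drives $F$ to an indicator
function. A recursion of the same
form appears when a probability distribution is compared with its
translate, scale by scale. In our case the outcome cannot be very close
to an indicator function, so $h$ can be substantial at only
$O(\log n)$ scales, however many scales the set $A$ occupies. This is
done in \ref{s:recursion}. Borrowed devices are credited where they
occur.

\section{Proof}

\subsection{}
Write $K:=K(A)$, so that $\sqrt{n/2}\le K\le n$. We may assume that $n$
is large, since any bounded range of $n$ is covered by increasing $C$.
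All $o(1)$ terms below are uniform in $A$. We may also assume that the
greatest common divisor of $A$ is $1$.

Let $B:=A\cup(-A)$. As $|\sum_{b\in B}\sgn(b)e^{ibt}|\le2K$, Parseval's
identity yields
\begin{equation}
\label{eq:form}
\Bigl|\sum_{b\in B}\sgn(b)\sum_{x\in\Z}f(x+b)\overline{g(x)}\Bigr|
\le2K\|f\|_2\|g\|_2\qquad(f,g\in\ell^2(\Z))\,.
\end{equation}

Take $f=1_{[0,2N)}$ and $g=1_{[-2N,0)}$, where $N$ is a positive integer.
The inner sum vanishes for $b<0$, equals $b$ for $0<b\le2N$, and is
non-negative for $b>2N$. Hence
\begin{equation}
\label{eq:dyadic}
|A\cap[N,2N]|\le4K\,.
\end{equation}

\subsection{}
Set
$$
\eps:=\frac1{K\log^2n}\,,
$$
and note that $n^{-2}\le\eps\le1/e$. Let $\xi_b$ $(b\in B)$ be independent
random variables, each taking the value $j=0,1,2,\dots$ with probability
$(1-\eps)\eps^j$. Denote by $\rho$ the distribution of
$\sum_{b\in B}\xi_b\,b$.

Adding $1$ to $\xi_b$ is an injective operation on the configurations
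$(\xi_b)$. It adds $b$ to the sum and multiplies the probability of a
configuration by $\eps$. Therefore
\begin{equation}
\label{eq:shift}
\rho(x+b)\ge\eps\rho(x)\qquad(x\in\Z,\ b\in B)\,.
\end{equation}
In particular, $\rho$ is positive everywhere on $\Z$.

The entropy of one variable $\xi_b$ is
$\log\frac1{1-\eps}+\frac{\eps}{1-\eps}\log\frac1\eps\le4\eps\log\frac1\eps$.
The entropy of $\rho$ is at most the sum of these $2n$ entropies, so
\begin{equation}
\label{eq:entropy}
\sum_x\rho(x)\log\frac1{\rho(x)}\le8n\eps\log\frac1\eps
\le\frac{16n}{K\log n}\,.
\end{equation}

From now on, $\P$ and $\E$ refer to an independent pair $(x,b)$, where
$x$ has the distribution $\rho$ and $b$ is uniform on $B$.

\subsection{}
If $\Phi(v)=\int e^{i\theta\cdot v}\,d\nu(\theta)$ is the Fourier
transform of a finite complex measure $\nu$ on $\R^m$, let $\|\Phi\|$ be
the total variation of $\nu$. This norm is submultiplicative and
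majorizes $\sup|\Phi|$. We claim that for every such $\Phi$ and every map
$\tau:\Z\to\R^m$,
\begin{equation}
\label{eq:test}
\bigl|\E\,\sgn(b)\,\Phi\bigl(\tau(x+b)-\tau(x)\bigr)\bigr|
\le\frac{K}{n\sqrt\eps}\,\|\Phi\|
=\frac{K^{3/2}\log n}{n}\,\|\Phi\|\,.
\end{equation}

It is enough to consider $\Phi(v)=e^{i\theta\cdot v}$. By
\eqref{eq:shift}, the number $u:=\log\frac{\rho(x+b)}{\eps\rho(x)}$ is
non-negative. So
$$
\rho(x)=\sqrt{\frac{\rho(x)\rho(x+b)}{\eps}}\;e^{-|u|/2}
=\sqrt{\frac{\rho(x)\rho(x+b)}{\eps}}\int_\R e^{isu}\,d\kappa(s)\,,
$$
where $\kappa$ is a Cauchy probability distribution. The expectation in
\eqref{eq:test} is thus equal to
$$
\frac1{2n\sqrt\eps}\int_\R\eps^{-is}
\sum_{b\in B}\sgn(b)\sum_xf_s(x+b)\overline{f_s(x)}\,d\kappa(s)\,,
$$
with $f_s(x):=\rho(x)^{1/2+is}e^{i\theta\cdot\tau(x)}$. Since
$\|f_s\|_2=1$, the claim follows from \eqref{eq:form}.

It remains to find $\tau$ and $\Phi$, with $\|\Phi\|=n^{o(1)}$, for which
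the left side of \eqref{eq:test} stays away from zero. In other words, we
have to recover the sign of $b$ from the increment of $\tau$.

\subsection{}
We first choose the scales. Let $w:=\lfloor\log\log n\rfloor$. Given
$r\in\{1,\dots,w\}$ and $a\in A$, let $N(a)$ be the least number of the
form $2^{rw+kw^2}$ $(k=0,1,\dots)$ that exceeds $a$. Call $a$ and $-a$
{\em good} if $a<2^{-w}N(a)$. If $a$ is not good, then
$$
\log_2a\in[(r-1)w,rw)+w^2\Z\,,
$$
and for a given $a$ this holds for just one $r$. We can therefore fix $r$
so that
\begin{equation}
\label{eq:good}
\P(b\text{ is not good})\le1/w\,.
\end{equation}

Let $N_1<\dots<N_m$ be the distinct values of $N(a)$, $a\in A$, and let
$N_0:=1$. These are powers of $2$, and $m\le n$. The {\em level} of
$b\in B$ is the index $l=l(b)$ for which $N(|b|)=N_l$; then
$N_{l-1}\le|b|<N_l$. The elements of $A$ of level $l$ lie in
$[2^{-w^2}N_l,N_l)$, so \eqref{eq:dyadic} gives
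\begin{equation}
\label{eq:level}
\P\bigl(l(b)=l\bigr)\le\frac{4Kw^2}n\qquad(1\le l\le m)\,.
\end{equation}

For $\omega\in\Z/N_m\Z$ and $0\le l\le m$, partition $\Z$ into the
intervals $[\omega+kN_l,\omega+(k+1)N_l)$, $k\in\Z$, and let $I_l(x)$ be
the one containing $x$. Thus
$$
\{x\}=I_0(x)\subset I_1(x)\subset\dots\subset I_m(x)\,.
$$
For $l\ge1$, let $I_l^-(x)$ and $I_l^+(x)$ be the parts of $I_l(x)$ lying
to the left and to the right of $I_{l-1}(x)$. For an everywhere positive
probability distribution $\lambda$ on $\Z$, define
$$
\tau_l^\omega(\lambda,x):=
\frac{\lambda(I_l^-(x))-\lambda(I_l^+(x))}{\lambda(I_l(x))}
\qquad(1\le l\le m)\,,
$$
and let $\tau(\lambda,x)\in[-1,1]^m$ be the average of the vector
$(\tau_l^\omega(\lambda,x))_l$ over $\omega$. As in \cite{GJ82}, the
averaging restores translation invariance: $\tau(\lambda,x)$ does not
change when $\lambda$ and $x$ are translated together.

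We shall apply \eqref{eq:test} with $\tau(x):=\tau(\rho,x)$. Write
$$
v=v(x,b):=\tau(x+b)-\tau(x)\in[-2,2]^m.
$$

\subsection{}
Let us check that, as a rule, the last appreciable coordinate of $v$ is
close to $\sgn b$. Precisely, with $l=l(b)$,
\begin{equation}
\label{eq:lead}
\Delta:=|v_l-\sgn b|+\sum_{j>l}|v_j|\to0
\quad\text{in probability as }n\to\infty\,.
\end{equation}

Let $b$ be good. For $j\ge l$, the proportion of those $\omega$ for which
$I_j(x)\ne I_j(x+b)$ is $|b|/N_j$. Since $\tau_j^\omega(\rho,x)$ depends
on $x$ only through $I_{j-1}(x)$, we get
$$
\sum_{j>l}|v_j|\le\sum_{j>l}\frac{2|b|}{N_{j-1}}\le4\cdot2^{-w}.
$$

Next, put
$$
q_j^\omega(x):=1-\frac{\rho(I_{j-1}(x))}{\rho(I_j(x))}\,,
$$
and let $q_j(x)$ be its average over $\omega$. We always have
$|\tau_l^\omega(\rho,x)|\le q_l^\omega(x)$. Suppose that $x+b\in I_l(x)$,
which fails for a proportion at most $2^{-w}$ of all $\omega$. As
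$|b|\ge N_{l-1}$, the interval $I_{l-1}(x)$ is contained in $I_l^-(x+b)$
if $b>0$, and in $I_l^+(x+b)$ if $b<0$. In both cases
$|\tau_l^\omega(\rho,x+b)-\sgn b|\le2q_l^\omega(x)$. Averaging over
$\omega$, we find that for good $b$,
$$
\Delta\le3q_l(x)+7\cdot2^{-w}.
$$

The inequality $1-s\le\log(1/s)$ gives, by telescoping,
$\sum_jq_j(x)\le\log(1/\rho(x))$. So, by \eqref{eq:level} and
\eqref{eq:entropy},
$$
\E\,q_{l(b)}(x)\le\frac{4Kw^2}n\cdot\frac{16n}{K\log n}
=\frac{64w^2}{\log n}=o(1)\,.
$$
Together with \eqref{eq:good}, this proves \eqref{eq:lead}.

\subsection{}
\label{s:recursion}
We now bound the Euclidean length $|v|$. Fix $b\in B$ and put
$\rho'(x):=\rho(x+b)$. By translation invariance,
$$
v(x,b)=\tau(\rho',x)-\tau(\rho,x)\,.
$$

Fix $\omega$ as well, set $\mu:=\rho+\rho'$, and consider the functions
$$
F_l(x):=\frac{\rho'(I_l(x))}{\mu(I_l(x))}\qquad(l=m,m-1,\dots,0)\,,
$$
with values in $[0,1]$. Let $I$ be an interval of the $l$-th partition,
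$l\ge1$, and let $J$ run over the intervals of the $(l-1)$-th partition
inside $I$. Write $p_J:=\rho(J)/\rho(I)$ and $p_J':=\rho'(J)/\rho'(I)$.
On $I$ we have $\mu(J)/\mu(I)=F_l\,p_J'+(1-F_l)p_J$, and hence
$$
F_{l-1}=F_l+F_l(1-F_l)\,h_l\,,\quad\text{where }
h_l:=\frac{\mu(I)}{\mu(J)}\,(p_J'-p_J)\text{ on }J\,.
$$
This is the recursion of \cite{NO17}, with $h_l$ in place of the cosine.
The $\mu$-average of $h_l$ over $I$ is zero, and that of $|h_l|$ is
$$
\delta_l:=\sum_J|p_J'-p_J|\,.
$$
We regard $\delta_l$ as a function on $\Z$, constant on each $I$. By the
definition of $\tau_l^\omega$,
\begin{equation}
\label{eq:delta}
|\tau_l^\omega(\rho',x)-\tau_l^\omega(\rho,x)|\le\delta_l(x)\,.
\end{equation}

To measure how far $F_l$ is from an indicator function, we integrate
$\sqrt{F_l(1-F_l)}$ rather than $F_l(1-F_l)$. This gives the Hellinger
integral, which decreases multiplicatively, as in Kakutani's theorem
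\cite{Kak48}. Namely,
\begin{align*}
\int_I\sqrt{F_l(1-F_l)}\,d\mu&=\sqrt{\rho(I)\rho'(I)}\,,
\\
\int_I\sqrt{F_{l-1}(1-F_{l-1})}\,d\mu
&=\sqrt{\rho(I)\rho'(I)}\,\sum_J\sqrt{p_Jp_J'}\,.
\end{align*}
By the Cauchy--Schwarz inequality,
$$
\delta_l^2\le4\sum_J\Bigl(\sqrt{p_J'}-\sqrt{p_J}\Bigr)^2
=8\Bigl(1-\sum_J\sqrt{p_Jp_J'}\Bigr),
$$
so that $\sum_J\sqrt{p_Jp_J'}\le e^{-\delta_l^2/8}$. The functions
$\delta_j$ with $j\ge l$ are constant on $I$. It follows that the numbers
$$
E_l:=\int_\Z\sqrt{F_l(1-F_l)}\,
\exp\Bigl(\frac18\sum_{j>l}\delta_j^2\Bigr)\,d\mu
$$
satisfy
$$
E_0\le E_1\le\dots\le E_m\le\tfrac12\mu(\Z)=1\,.
$$

At the end of the recursion, \eqref{eq:shift} gives
$$
\sqrt{F_0(x)(1-F_0(x))}\,\mu(x)=\sqrt{\rho(x)\rho'(x)}
\ge\sqrt\eps\,\rho(x)\,.
$$
Therefore
$$
\sum_x\rho(x)\exp\Bigl(\frac18\sum_{l=1}^m\delta_l(x)^2\Bigr)
\le\eps^{-1/2}\le n\,.
$$
Now use \eqref{eq:delta} and average over $\omega$ and $b$. Since the
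function $e^{|v|^2/8}$ is convex, we obtain $\E\,e^{|v|^2/8}\le n$.

Put
$$
d:=\bigl\lceil40\sqrt{\log n}\,\bigr\rceil,\qquad L:=\frac{d^2}{100}\,,
\qquad V:=\{v\in[-2,2]^m:\ |v|^2\le L\}\,.
$$
Then $16\log n\le L\le C\log n$, and the last estimate implies
\begin{equation}
\label{eq:short}
\P(v\notin V)\le1/n\,.
\end{equation}

\subsection{}
Our next task is to build a function on $V$ that reads the sign of the
last appreciable coordinate. We pass through the coordinates from the last
to the first, and damp each contribution by a factor that becomes small
once an appreciable coordinate has been met. The factor must be a
polynomial of low degree. Chebyshev polynomials serve a similar purpose in
\cite{BEK99} and \cite{KS06}.

Let $T_d$ be the Chebyshev polynomial of degree $d$, and let
$$
P(u):=\frac{1-T_d(1-u/L)}{100u}\,.
$$
If $1-u/L=\cos\varphi$, then
$P(u)=\bigl(\frac{\sin(d\varphi/2)}{d\sin(\varphi/2)}\bigr)^2$. Thus $P$ is
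a polynomial of degree $d-1$ with $P(0)=1$, and
$$
0\le P(u)\le\min\Bigl\{1,\frac1{50u}\Bigr\}\qquad(0<u\le L)\,.
$$
Recall Markov's inequality: a real polynomial $p$ of degree at most $k$
satisfies $\max_{[-1,1]}|p'|\le k^2\max_{[-1,1]}|p|$. It gives
$|T_d^{(j)}(1)|\le d^{2j}$, so the coefficient of $u^j$ in $P$ has modulus
at most $100^j/(j+1)!$. Hence
\begin{equation}
\label{eq:coeff}
P(u)^2=\sum_{0\le s<2d}g_su^s,\qquad g_0=1,\qquad\sum_s|g_s|\le C\,.
\end{equation}

Set $\alpha(y):=1-\cos y$ and $\beta(y):=y-\sin y$. For $|y|\le2$,
$$
|\beta(y)|\le y^2/3\le\alpha(y)\le y^2/2\le|y|\,.
$$
Define
$$
\Psi(v):=\sum_{j=1}^m\beta(v_j)\,P(R_j)^2,\quad\text{where }
R_j:=\sum_{k>j}\alpha(v_k)\,.
$$

Let $v\in V$; then $0\le R_j\le L$. For any $y\ge0$, the indices $j$ with
$y\le R_j<y+1$ are consecutive, and the sum of $\alpha(v_j)$ over them is
at most $1+2=3$. So the terms of $\Psi(v)$ with $R_j<1/3$ contribute at
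most $3$ in modulus, while
\begin{equation}
\label{eq:tail}
\sum_{j:\,R_j\ge1/3}|\beta(v_j)|\,P(R_j)^2
\le\frac3{2500}\sum_{k\ge0}\frac1{(k+1/3)^2}<\frac1{50}\,.
\end{equation}
In particular, $|\Psi|\le4$ on $V$.

Suppose now that $v=v(x,b)\in V$ and that the quantity $\Delta$ in
\eqref{eq:lead} is small. Let $l=l(b)$. The terms with $j>l$ contribute at
most $\Delta$. Since $R_l\le\Delta$, \eqref{eq:coeff} shows that the
$l$-th term equals $(1-\sin1)\sgn b+O(\Delta)$. For $j<l$ we have
$R_j\ge\alpha(v_l)\ge1-\cos1-\Delta\ge1/3$, so these terms are covered by
\eqref{eq:tail}. As $1-\sin1>0.15$, we conclude that
$\sgn(b)\Psi(v)\ge1/8$ whenever $\Delta$ is below an absolute constant.
In view of \eqref{eq:lead} and \eqref{eq:short},
\begin{equation}
\label{eq:corr}
\E\,\sgn(b)\,\Psi(v)\,1_V(v)\ge\frac18-o(1)\,.
\end{equation}

\subsection{}
\label{s:linear}
We still have to replace $\Psi$ by the Fourier transform of a measure. We
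begin with simpler functions, using a device in the spirit of M\'ela
\cite{Mel82}. We claim that for complex $c_j$ with $|c_j|\le1$, each of the
sums
$$
\sum_jc_j\alpha(v_j)\,,\qquad\sum_jc_j\beta(v_j)
$$
can be approximated on $V$, with error at most $1/n$, by the Fourier
transform of a measure of total variation at most $C\log^3n$.

Assume first that $0\le c_j\le1$, and let $z$ be either of the functions
$$
z_\pm(v):=\sum_jc_j\bigl(e^{\pm iv_j}-1\mp iv_j\bigr)
=-\sum_jc_j\alpha(v_j)\mp i\sum_jc_j\beta(v_j)\,.
$$
Then $|z|\le L$ on $V$. For $t\ge0$, the function $e^{tz_+(v)}$ is the
characteristic function of a vector of independent centered Poisson
variables, and $z_-(v)=z_+(-v)$. So $\|e^{tz}\|=1$.

Let $D:=\lceil\log n\rceil$. By Markov's inequality and the Hahn--Banach
theorem, there is a real measure $\sigma$ on $[0,1]$, of total variation
at most $2D^2$, such that $\int p\,d\sigma=p'(0)$ for all polynomials $p$
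of degree at most $D$. The function
$$
\tilde z:=L\int_0^1e^{tz/L}\,d\sigma(t)
$$
satisfies $\|\tilde z\|\le2LD^2\le C\log^3n$. Expanding the exponential,
we see that on $V$, for large $n$,
$$
|\tilde z-z|\le2LD^2\sum_{k>D}\frac1{k!}\le n^{-2}.
$$

For general $c_j$, split the real and imaginary parts into their positive
and negative parts. Each of the two sums becomes a linear combination of
eight functions of the form $z_\pm$, with coefficients of modulus $1/2$.
This proves the claim.

\subsection{}
The condition $k>j$ in the definition of $R_j$ is removed by the usual
expansion of the triangular projection (cf.\ \cite{KP70}). Let
$\zeta:=e^{\pi i/m}$. The Fourier series of the indicator function of
$\{1,\dots,m\}$ in $\Z/2m\Z$ gives, for $1\le j,k\le m$,
$$
1_{\{k>j\}}=\sum_{r=0}^{2m-1}\gamma_r\,\zeta^{r(k-j)},\qquad
\sum_r|\gamma_r|\le C\log(2m)\le C\log n\,.
$$
Hence, for every integer $s\ge0$, the sum $\sum_j\beta(v_j)R_j^s$ equals
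$$
\sum_{r_1,\dots,r_s}\gamma_{r_1}\cdots\gamma_{r_s}
\Bigl(\sum_j\zeta^{-(r_1+\dots+r_s)j}\beta(v_j)\Bigr)
\prod_{\ell=1}^s\Bigl(\sum_k\zeta^{r_\ell k}\alpha(v_k)\Bigr).
$$

Replace each of the $s+1$ sums in parentheses by its approximation from
\ref{s:linear}. Let $Q:=C\log^3n$ be a common bound for
$\sum_r|\gamma_r|$, for the norms of these approximations, and for the
moduli of the original sums on $V$. The resulting function has norm at
most $Q^{2s+1}$, and on $V$ it differs from $\sum_j\beta(v_j)R_j^s$ by at
most $(s+1)Q^{2s}/n$.

Multiply by $g_s$ and sum over $s<2d$. By \eqref{eq:coeff}, we get a
function $\Phi$ with
$$
\|\Phi\|\le CQ^{4d}\le\exp\bigl(C\sqrt{\log n}\,\log\log n\bigr)
$$
and
$$
\sup_V|\Phi-\Psi|\le CdQ^{4d}/n=o(1)\,.
$$
By \eqref{eq:short}, the event $v\notin V$ contributes at most
$\|\Phi\|/n=o(1)$ to the expectation of $\sgn(b)\Phi(v)$. So
\eqref{eq:corr} and \eqref{eq:test} give, for large $n$,
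$$
\frac1{10}\le\bigl|\E\,\sgn(b)\,\Phi(v)\bigr|
\le\frac{K^{3/2}\log n}n\,\exp\bigl(C\sqrt{\log n}\,\log\log n\bigr)\,.
$$
This is the required lower bound for $K$. Combined with Bourgain's
estimate $M(n)\le Cn^{2/3}$, it gives $M(n)=n^{2/3+o(1)}$, and the theorem
is proved.

\begin{remark}
The same lower bound holds for $\sum_{a\in A}c_a\sin at$ with arbitrary
coefficients $c_a\ge1$. One may assume that the uniform norm $K$ of this
sum is at most $n$, and then repeat the proof, choosing $b$ with
probability proportional to $c_{|b|}$ and counting with the weights $c_a$
in \eqref{eq:dyadic}.

The frequencies may also be distinct positive real numbers. Indeed, take a
basis of the group they generate and replace its elements by nearby
rationals. The frequencies stay distinct and positive, and by Kronecker's
theorem the supremum over $\R$ does not increase.

Our argument does not remove the factor
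$\exp(-C\sqrt{\log n}\,\log\log n)$, and we do not know whether
$$
\liminf_{n\to\infty}\frac{M(n)}{n^{2/3}}>0\,.
$$
\end{remark}

\end{document}
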